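\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\rad}{rad}

\title[The dense phase of the self-avoiding walk]{The onset of the dense phase for the self-avoiding walk in dimension $d\geq 5$: the box and the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nearest-neighbour self-avoiding walk in a large box or torus of dimension $d\geq5$, at fugacity $e^h/\mu$, where $\mu$ is the connective constant. For $h>0$ the walk fills a positive fraction of the volume. We prove that, as $h\downarrow0$, the free energy per site is equivalent to $h^2/2v$ and the density to $h/v$, where $v$ is the excluded volume of two independent walks. The transition to the dense phase is thus of second order, with mean-field exponents, and Flory's formula for the entropy of a confined polymer holds with its exact constant.

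\bigskip
\noindent\textsc{R\'esum\'e:} Nous \'etudions la marche auto-\'evitante confin\'ee dans une grande bo\^ite ou un grand tore de dimension $d\geq5$, \`a la fugacit\'e $e^h/\mu$. Quand $h\downarrow0$, l'\'energie libre par site est \'equivalente \`a $h^2/2v$ et la densit\'e \`a $h/v$, o\`u $v$ est le volume exclu de deux marches ind\'ependantes.
\end{abstract}

\maketitle

\section{Introduction}
The self-avoiding walk is the standard lattice model of a polymer in a good solvent (\cite{MS}). When it is confined to a finite volume and each step is given a fugacity, it has two phases. At small fugacity it visits a vanishing fraction of the sites, and at large fugacity a positive fraction.

The model in a square was studied by Whittington and Guttmann in 1990 (\cite{WG}). Madras proved in 1995 (\cite{Ma}) that, in every dimension, the transition takes place at the inverse of the connective constant, and he discussed its critical exponents. Duminil-Copin, Kozma and Yadin (\cite{DKY}) showed that the supercritical walk is space-filling and raised the question of its density. Above dimension four, Flory's mean-field theory (\cite{Fl}) predicts that the density is linear, and the free energy quadratic, in the distance to the critical point.

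This prediction is known on the complete graph, where the model is solvable (\cite{De}, \cite{Sl20}). The dense phase of a weakly self-avoiding walk on a hierarchical lattice was studied in \cite{GI}. On $\Z^d$ with $d\geq5$, the lace expansion describes the walk at and below the critical point (\cite{HS}, \cite{Ha}). It has been carried to finite volumes in \cite{Sl23} (hypercube), \cite{MiS} (weakly self-avoiding walk on a torus) and \cite{Liu} (self-avoiding walk on a torus). These works concern lengths up to the square root of the volume, and they leave the dense phase open. To our knowledge, the order at which the free energy vanishes had not been determined on $\Z^d$ for any $d\geq5$.

Here we prove Flory's prediction, with the exact constant, for the usual nearest-neighbour walk in every dimension $d\geq5$. One step of our argument resembles Vargas's proof (\cite{Va}) of Sinai's local limit theorem for directed polymers. A stretch of path on which the interaction is dropped acts only through its transition kernel. Since this kernel is flat, the pieces attached to its ends decouple, and the errors are controlled by an $L^2$ computation with two replicas. In \cite{Va} there is one such stretch, between the two ends of the polymer. We use a number of them proportional to the volume. This turns the walk into a gas of freely placed pieces, and a two-replica computation identifies their pair interaction.

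Two tools from the theory of independent sets then give the free energy of the gas: the algorithm of Kleitman and Winston (\cite{KW}) for the upper bound, and the occupancy method of Davies, Jenssen, Perkins and Roberts (\cite{DJPR}, see also \cite{JJP}) for the lower bound. Our division of space into cells is modelled on the treatment of the dilute Bose gas by Lieb and Yngvason (\cite{LY}).

The rest of this section defines the two models. Section 2 recalls what is known about the free walk and states our results. Section 3 contains the proofs.

\subsection{The walk in a box}
\begin{itemize}
\item A \emph{walk} is a nearest-neighbour path $\omega=(\omega_0,\dots,\omega_t)$ with distinct vertices. Its length is $|\omega|=t$ and its radius is $\rad(\omega)=\max_s|\omega_s-\omega_0|$, where $\Z^d$ carries the supremum norm. We often identify a walk with its set of vertices.
\item Let $c_t$ be the number of $t$-step walks from $0$ in $\Z^d$, and $c_t(x)$ the number of those which end at $x$. Let $P_t$ be the uniform law on these $c_t$ walks, with expectation $E_t$. We put
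$$\mu=\lim_{t\to\infty}c_t^{1/t}=\inf_{t\geq1}c_t^{1/t},\qquad z=1/\mu .$$
\item Let $\Lambda_n=\{1,\dots,n\}^d$. For $h\in\R$, the partition function is
$$Z_n(h)=\sum_{\omega\subset\Lambda_n}(ze^h)^{|\omega|}.$$
We write $Z^\times_n(h)$ for the same sum over the walks from $(1,\dots,1)$ to $(n,\dots,n)$, which is the model of \cite{WG} and \cite{Ma}.
\end{itemize}

\subsection{The walk on a torus}
\begin{itemize}
\item Let $\T_n=(\Z/n\Z)^d$ with $n\geq3$, and let $Z^\T_n(h)$ be the sum of $(ze^h)^{|\omega|}$ over all walks of $\T_n$. Clearly
\begin{equation}\label{eq:order}
Z_n^\times(h)\leq Z_n(h)\leq Z_n^\T(h).
\end{equation}
\item In each of the three cases, the polymer measure $\mathbb{P}_{n,h}$ gives to $\omega$ a probability proportional to $(ze^h)^{|\omega|}$.
\end{itemize}

\section{Study of the walk when the fugacity is close to critical}
We assume throughout that $d\geq5$.

\subsection{The free walk}
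Let $G(x)=\sum_{t\geq0}c_t(x)z^t$. The following theorem is all that we take from the lace expansion.

\begin{theorem}[Hara and Slade, 1992; Hara, 2008]\label{th:known}
\leavevmode
\begin{enumerate}
\item[(i)] The sequence $c_tz^t$ has a finite positive limit.
\item[(ii)] Under $P_t$, the linearly interpolated path $(\omega_{ts}/\sqrt t)_{s\in[0,1]}$ converges in law to a Brownian motion with a positive diffusion constant.
\item[(iii)] The function $G$ is finite, and $\|x\|_2^{d-2}G(x)$ has a finite positive limit as $|x|\to\infty$.
\end{enumerate}
\end{theorem}

Points (i) and (ii) are proved in \cite{HS}, and point (iii) in \cite{Ha}.

For two walks, let $V(\omega,\omega')$ be the number of $x\in\Z^d$ such that $\omega$ meets $\omega'+x$. Our two-replica estimate says that, on average over any large family of walks, the indicator of an intersection can be replaced by a multiple of the number of intersections.

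\begin{proposition}\label{pr:v}
There is $v\in(0,1]$ such that
\begin{equation}\label{eq:v}
E_\ell\otimes E_\ell\,\big|\ell^{-2}V(\omega,\omega')-v\big|\underset{\ell\to\infty}{\longrightarrow}0 .
\end{equation}
Moreover, there is a sequence $\eta_\ell\to0$ such that, for every finite set $\cA$ of $\ell$-step walks with arbitrary starting points,
\begin{equation}\label{eq:form}
\Big|\sum_{\gamma,\gamma'\in\cA}\big(1_{\gamma\cap\gamma'\neq\emptyset}-v\,\#(\gamma\cap\gamma')\big)\Big|\leq\eta_\ell\,\ell^2c_\ell\,\#\cA .
\end{equation}
\end{proposition}

We call $v$ the \emph{excluded volume}.

\subsection{The confined walk}
The existence of the free energy is essentially known (see \cite{WG}, \cite{Ma}, and \cite{GJO} for free endpoints in the plane). We need it in a quantitative form.

\begin{proposition}\label{pr:f}
For every $h$, the sequences $n^{-d}\ln Z_n(h)$ and $n^{-d}\ln Z^\times_n(h)$ have a common limit $f(h)$, which vanishes for $h\leq0$. There is $C=C(d)$ such that
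\begin{equation}\label{eq:super}
f(h)\geq\frac{\ln Z_n(h)-Cn}{(n+1)^d}\qquad\text{for all }n\geq1,\ h\in[0,1].
\end{equation}
\end{proposition}

Our main result is the following.

\begin{theorem}\label{th:main}
Let $d\geq5$. As $h\downarrow0$,
$$f(h)\sim\frac{h^2}{2v}.$$
The same equivalent holds for the upper and lower limits of $n^{-d}\ln Z_n^\T(h)$ as $n\to\infty$.
\end{theorem}

\begin{corollary}[Density]\label{co:density}
Consider any of the three polymer measures, and let $\epsilon\in(0,1)$. For every small enough $h>0$,
$$\varlimsup_{n\to\infty}n^{-d}\ln\mathbb{P}_{n,h}\Big(\Big|\frac{|\omega|}{n^d}-\frac hv\Big|>\epsilon\frac hv\Big)<0 .$$
At the critical point, $\varlimsup_n n^{-d}\ln\mathbb{P}_{n,0}(|\omega|>\rho n^d)<0$ for every $\rho>0$.
\end{corollary}

\begin{corollary}[Flory's formula]\label{co:flory}
Let $c_{t,n}$ be the number of $t$-step walks in $\Lambda_n$, or in $\T_n$, and let $\epsilon>0$. If $\rho>0$ is small enough and $t=\lfloor\rho n^d\rfloor$, then for all large $n$
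$$\mu^te^{-(v+\epsilon)t^2/2n^d}\leq c_{t,n}\leq\mu^te^{-(v-\epsilon)t^2/2n^d}.$$
\end{corollary}

\begin{rem}
Heuristically, the walk has $t^2/2$ pairs of monomers, and each pair costs a factor $1-v/n^d$. The constant $v$ accounts for the fact that intersections come in clusters. Maximizing $h\rho-v\rho^2/2$ over $\rho$ gives the density $h/v$ and the free energy $h^2/2v$.
\end{rem}

\begin{rem}
We let $n\to\infty$ before $h\downarrow0$, so our results do not describe the finite-size critical window. We also do not prove that $f$ is differentiable at every $h>0$.
\end{rem}

\section{Proofs}
The upper bound in theorem \ref{th:main} rests on two relations: the two-replica estimate (\ref{eq:form}) and the kernel bound (\ref{eq:q}). The lower bound rests on (\ref{eq:v}) and on (\ref{eq:ac}), which compares a bridge with a free walk.

The letters $c,C$ denote positive constants which depend only on $d$. We record four consequences of theorem \ref{th:known}.

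\begin{enumerate}
\item[(F1)] We have $1\leq c_tz^t\leq C$. Hence, under $P_t$, the portion of the walk between times $s$ and $s+j$, translated to the origin, has law at most $CP_j$. In particular $P_t(\omega_{s+j}-\omega_s=x)\leq Cc_j(x)z^j$.
\item[(F2)] We have $c\leq(1+|x|)^{d-2}G(x)\leq C$. So $G$ is square summable, $G*G$ is bounded and vanishes at infinity, and $\epsilon_w:=\|\sum_{t>w}c_t(\cdot)z^t\|_2$ tends to $0$ as $w\to\infty$.
\item[(F3)] We have $\max_xP_t(\omega_t=x)\to0$. For every $u>0$,
$$\varlimsup_{t\to\infty}\max_{s\leq t}P_s(\rad>u\sqrt t)\leq Ce^{-cu^2},\qquad
\varliminf_{t\to\infty}P_t(\rad\leq u\sqrt t)\geq ce^{-C/u^2}.$$
\item[(F4)] Take two independent uniform walks. Start the second at the end of the first plus a vector $X$, independent of their steps. By (F1), they meet with probability at most $CE[(G*G)(X)]$, which tends to $0$ with $\max_xP(X=x)$. By (F1) and the Cauchy--Schwarz inequality, the probability that they meet more than $w$ steps before the end of the first, or more than $w$ steps after the start of the second, is at most $C\epsilon_w$.
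\end{enumerate}

\subsection{Proof of proposition \ref{pr:v}}
We begin with a law of large numbers for local functions of the walk, uniform in a Fourier parameter.

\begin{lemma}\label{le:lln}
Let $\varphi$ be a real function of $2w$ consecutive steps, and let $\varphi_s$ be its value on the steps of $\omega$ between times $s-w$ and $s+w$. There is a number $\langle\varphi\rangle$ such that
$$\sup_{\xi\in[-\pi,\pi]^d}E_t\Big|\frac1t\sum_{s=w}^{t-w}e^{i\xi\cdot\omega_s}(\varphi_s-\langle\varphi\rangle)\Big|\underset{t\to\infty}{\longrightarrow}0 .$$
\end{lemma}

\proof
Fix $\xi$. For a $t$-step walk from $0$, put $X_s=e^{i\xi\cdot\omega_s}\varphi_s$ if $w\leq s\leq t-w$, and $X_s=0$ otherwise. Let $X_I$ be the average of $X_s$ over an interval $I$, and let $M(\omega)=X_{[0,t)}$.

Take $t=4^J$. Let $e_b$ be the mean of $E_t|X_I|^2$ over the dyadic intervals $I\subset[0,t)$ of length $b$. Then $0\leq e_b\leq\|\varphi\|_\infty^2$. Moreover $4(e_b-e_{2b})$ is the mean of $E_t|X_{I^-}-X_{I^+}|^2$ over the dyadic intervals of length $2b$, with halves $I^\pm$. Hence there are $b\geq2^J$ and $a\geq0$ such that $I^-=[a,a+b)$ and $I^+=[a+b,a+2b)$ satisfy
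\begin{equation}\label{eq:halves}
E_t|X_{I^-}-X_{I^+}|^2\leq4\|\varphi\|_\infty^2/J .
\end{equation}

Let $\omega^1,\dots,\omega^4$ be independent uniform walks of lengths $a,b,b,t$. Let $e$ be $0$ or a unit vector. Concatenate the four walks, inserting the step $e$ between $\omega^2$ and $\omega^3$ if $e\neq0$. Fix $w'$. Let $B$ be the event that only consecutive walks meet, and only within $w'$ steps of their junction. By (F3) and (F4), $B$ has probability at least $1-C\epsilon_{w'}-o(1)$ as $J\to\infty$.

On $B$, we get a walk by erasing at each junction at most one loop, of length at most $2w'+1$. Let $\tilde\omega$ consist of its first $t$ steps. The quadruple is determined by $\tilde\omega$, by the loops and their positions (boundedly many choices), and by the discarded final part, a walk of length $a+2b+O(w')$. Each quadruple has probability at most $z^{a+2b+t}$. By (F1), the law of $\tilde\omega$ on $B$ is therefore at most $C(w')P_t$.

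So (\ref{eq:halves}) applies to $\tilde\omega$, up to the factor $C(w')$. Loops have zero displacement, hence on $B$
$$X_{I^-}(\tilde\omega)=e^{i\xi\cdot\omega^1_a}M(\omega^2)+o(1),\qquad
X_{I^+}(\tilde\omega)=e^{i\xi\cdot(\omega^1_a+\omega^2_b+e)}M(\omega^3)+o(1).$$
Letting $J\to\infty$ and then $w'\to\infty$, we obtain
\begin{equation}\label{eq:glue}
M(\omega^2)-e^{i\xi\cdot(\omega^2_b+e)}M(\omega^3)\longrightarrow0\quad\text{in probability.}
\end{equation}

If $\xi=0$, then (\ref{eq:glue}) says that two independent copies of a bounded variable are close. Along a subsequence, $M(\omega^3)$ thus tends in probability to a constant, which we call $\langle\varphi\rangle$. From here on, replace $\varphi$ by $\varphi-\langle\varphi\rangle$. If $\xi\neq0$, compare (\ref{eq:glue}) for $e=0$ and for a unit vector with $e^{i\xi\cdot e}\neq1$. This gives $M(\omega^3)\to0$ in probability.

In all cases, given $\xi_0$ and $\epsilon>0$, there is $b\geq w/\epsilon$ such that $E_b|M|<\epsilon$ at $\xi_0$, and hence in a neighbourhood of $\xi_0$. Cut a $t$-step walk into portions of length $b$. By (F1), in this neighbourhood, $E_t|M|\leq C\epsilon+\|\varphi\|_\infty(2\epsilon+b/t)$. We conclude by compactness. \qed

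\medskip
\noindent\emph{Proof of proposition \ref{pr:v}.}
Let $\omega,\omega'$ be independent with law $P_\ell$, and write $E$ for the expectation. Put $N(x)=\#(\omega\cap(\omega'+x))$ and
$$N_{s,t}=N(\omega_s-\omega'_t)=\#\{(s',t'):\omega_{s'}-\omega_s=\omega'_{t'}-\omega'_t\}\geq1 .$$
For any number $v$, the function $D(x)=1_{N(x)>0}-vN(x)$ has Fourier transform
$$\hat D(\xi)=\sum_{s,t=0}^{\ell}e^{i\xi\cdot(\omega_s-\omega_t')}\Big(\frac1{N_{s,t}}-v\Big).$$
Let $N^w_{s,t}$ count only the pairs with $|s'-s|\leq w$ and $|t'-t|\leq w$. By (F1) and (F2), $EN_{s,t}\leq C$ and $P(N_{s,t}\neq N^w_{s,t})\leq C\epsilon_w$.

For $w\leq s,t\leq\ell-w$, the variable $1/N^w_{s,t}$ is a fixed finite sum of products $\varphi_s(\omega)\psi_t(\omega')$. Let $v_w$ be the corresponding sum of the $\langle\varphi\rangle\langle\psi\rangle$. Lemma \ref{le:lln} gives
$$\varlimsup_{\ell\to\infty}\sup_\xi\ \ell^{-2}E\Big|\sum_{s,t}e^{i\xi\cdot(\omega_s-\omega_t')}\Big(\frac1{N_{s,t}}-v_w\Big)\Big|\leq C\epsilon_w .$$
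Taking $\xi=0$ shows that $v_w$ converges. Let $v$ be its limit. Jensen's inequality and $1\leq EN_{s,t}\leq C$ give $v\in(0,1]$. As $|\hat D|\leq(\ell+1)^2$, we get
$$\eta_\ell:=\ell^{-2}\sup_\xi\big(E|\hat D(\xi)|^2\big)^{1/2}\longrightarrow0 .$$
The case $\xi=0$ is (\ref{eq:v}).

Finally put $F_\omega(x)=1_{\omega+x\in\cA}$. The sum in (\ref{eq:form}) is $c_\ell^2E\sum_{x,x'}F_\omega(x)F_{\omega'}(x')D(x'-x)$. By Plancherel's identity and the Cauchy--Schwarz inequality, its modulus is at most
$$c_\ell^2\int E\big[|\hat F_\omega||\hat F_{\omega'}||\hat D|\big]\frac{d\xi}{(2\pi)^d}
\leq c_\ell^2\,\eta_\ell\ell^2\int E|\hat F_\omega|^2\frac{d\xi}{(2\pi)^d}=\eta_\ell\ell^2c_\ell\,\#\cA .$$
\qed

\subsection{Proof of proposition \ref{pr:f}}
We push the endpoints to the boundary by P\'osa rotations (\cite{Po}), in the spirit of \cite{GJO}. Here $C$ may also depend on $h$, but it is uniform for $h\in[0,1]$.

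Let $\omega\subset\Lambda_n$ have length $t$, and suppose that $y=\omega_t+e_1\in\Lambda_n$. If $y\notin\omega$, append $y$. If $y=\omega_{t-1}$, delete the last step. If $y=\omega_j$ with $j<t-1$, replace $\omega$ by
$$(\omega_0,\dots,\omega_j,\omega_t,\omega_{t-1},\dots,\omega_{j+1}).$$
The new endpoint is $y$, or a neighbour of $y$ other than $\omega_t$. So its first coordinate has increased. This move fixes $\omega_0$, changes the length by at most one, and is at most $(2d+2)$-to-one.

After fewer than $n$ moves, the endpoint lies on the face $x_1=n$. In the same way we bring the other end to the face $x_1=1$. The walks which join these two faces thus have total weight at least $C^{-n}Z_n(h)$. Extending them to the corners within the hyperplanes $x_1=0$ and $x_1=n+1$ gives $Z_n(h)\leq C^nZ^\times_{n+2}(h)$.

Next, arrange $j^d$ translates of $\Lambda_n$ in $j^{d-1}$ contiguous rows parallel to $e_1$. Leave an empty hyperplane between consecutive cubes of a row, and at both ends. Choose a face-to-face walk in each cube. Join these walks within the empty hyperplanes, first along each row and then from each row to an adjacent one, in snake order. Each junction takes at most $Cn$ steps, so
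$$Z_{j(n+1)+1}(h)\geq(C^{-n}Z_n(h))^{j^d}.$$
Since $Z_n(h)$ increases with $n$, this proves (\ref{eq:super}) for the lower limit, and letting $n\to\infty$ shows that the limit exists. For $h\leq0$, (F1) gives $1\leq Z_n(h)\leq Cn^{2d}$. \qed

\subsection{Proof of theorem \ref{th:main}: the upper bound}
In this subsection and the next one, $K$ is a large integer and
$$r=\lceil h^{-1/2}\rceil,\qquad \ell=Kr^2 .$$
We always let $h\downarrow0$ last. Note that $h\ell\geq K$ and $h\ell\to K$.

The first lemma plays a role similar to that of the local limit theorem used in \cite{Va}. We obtain a flat kernel by averaging over lengths.

\begin{lemma}\label{le:q}
Let $g(x)=L^{-1}\sum_{t=1}^Lc_t(x)z^t$, and let $q=g^{*d}$ be its $d$-fold convolution. Then
\begin{equation}\label{eq:q}
\sup_xq(x)\leq CL^{-d/2}.
\end{equation}
Consequently,
\begin{equation}\label{eq:tail}
\sup_x\sum_{s>t}c_s(x)z^s\leq Ct^{1-d/2}\qquad\text{for all }t\geq1 .
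\end{equation}
\end{lemma}

\proof
We have $\|g\|_1\leq C$ and $g\leq G/L$. On $|x|\leq\sqrt L$ use the second bound and (F2). On $|x|>\sqrt L$ use $g\leq CL^{-d/2}$ and the first bound. This gives $\|g\|_{d/(d-1)}\leq CL^{-1/2}$, and (\ref{eq:q}) follows from Young's inequality.

Cut off the beginning of a walk $d$ portions with lengths in $\{1,\dots,L\}$, and average over these lengths. We get
$$\sum_{dL<s\leq2dL}c_s(x)z^s\leq\|q\|_\infty\sum_{s\leq2dL}c_sz^s\leq CL^{1-d/2}.$$
Summing over dyadic values of $L$ proves (\ref{eq:tail}). \qed

\medskip
Put $R=K^2r$ and $p=(1+3K^{-1/2})^{-d}v\ell^2R^{-d}$, so that $p\to0$ with $h$. Let $\cX$ be the set of $\ell$-step walks which start in $\Lambda_R$ and have radius at most $R/\sqrt K=K\sqrt\ell$. Let $n_0=c_\ell R^d\geq\#\cX$. Let $Q_j$ be $n_0^{-j}$ times the number of $j$-tuples of pairwise disjoint elements of $\cX$.

\begin{lemma}\label{le:cell}
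If $h$ is small enough and $0\leq K'\leq2K-3-\ln K$, then
$$\sup_{j\geq0}e^{K'j}Q_j\leq\exp\Big(\frac{(K'+3+\ln K)^2}{2p}\Big).$$
\end{lemma}

\proof
Let $\cA\subset\cX$ satisfy $\#\cA\geq e^{-5K}n_0$. Its elements lie in a cube of side at most $(1+2K^{-1/2})R$. By the Cauchy--Schwarz inequality,
$$\sum_{\gamma,\gamma'\in\cA}\#(\gamma\cap\gamma')=\sum_u\#\{\gamma\in\cA:u\in\gamma\}^2\geq\frac{(\ell\,\#\cA)^2}{(1+2K^{-1/2})^dR^d}.$$
The error in (\ref{eq:form}) is at most $\eta_\ell e^{5K}\ell^2R^{-d}(\#\cA)^2$. For small $h$, at least $p(\#\cA)^2$ ordered pairs of $\cA$ therefore intersect. In particular, some element of $\cA$ meets at least $p\,\#\cA$ elements of $\cA$, itself included.

Let $Y$ be a set of $j$ disjoint elements of $\cX$, where $j\leq j_0:=\lceil4K/p\rceil$, so that $pj\leq5K$. We run the algorithm of \cite{KW}, starting from $\cA=\cX$. Select the element $\gamma$ of $\cA$ which meets the most elements of $\cA$, breaking ties by a fixed order. If $\gamma\notin Y$, delete it from $\cA$. If $\gamma\in Y$, record it and delete from $\cA$ all the elements which meet it. Repeat.

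Let $\cA_i$ be the current set after $i$ records. It contains the unrecorded elements of $Y$. It depends only on the set of the first $i$ records, since the algorithm applied to that set runs identically up to that point. By the first paragraph,
$$\#\cA_i\leq\max(e^{-pi},e^{-5K})\,n_0=e^{-pi}n_0 .$$

Write $j=j_1+\dots+j_K$ with $j_a\leq\lceil j/K\rceil$. To specify $Y$, give the set of the first $j_1$ records, then the set of the next $j_2$, and so on. This yields
$$Q_j\leq\frac{j!}{j_1!\cdots j_K!}\exp\Big(-p\sum_{a<b}j_aj_b\Big)\leq K^je^{-\frac p2(j^2-j^2/K-j)}\leq(e^3K)^je^{-pj^2/2}.$$
The lemma follows for $j\leq j_0$, and we also get $e^{K'j_0}Q_{j_0}\leq1$. Since $Q_{j+j_0}\leq Q_jQ_{j_0}$, it follows for all $j$. \qed

\medskip
\noindent\emph{Proof of the upper bound.}
By (\ref{eq:order}), it suffices to treat the torus. Every walk of $\T_n$ lifts to a walk of $\Z^d$. We cut it into successive \emph{units}. A unit consists of a \emph{connector}, made of $d$ portions with lengths in $\{1,\dots,r^2\}$, followed by a \emph{block} of length $\ell$. We stop when the next unit does not fit, which leaves at most $(K+d)r^2$ steps. We average over independent uniform choices of the lengths of the portions.

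We keep only two constraints: each portion, each block and the remainder is self-avoiding, and the blocks are pairwise disjoint. The connectors with displacement $x$ then have total weight $q(x)$, with $L=r^2$. A block has weight $z^\ell$. The factors $e^h$ contribute at most $e^{K+d+1}$ per unit. The starting point and the remainder contribute at most $C(h,K)n^d$.

Call a unit \emph{regular} if the displacement of its connector is at most $R$ and the radius of its block is at most $K\sqrt\ell$. By (F3), the irregular units, counted up to translation, have total weight at most $Ce^{K-cK^2}\leq1/4$ for $K$ large and $h$ small.

Divide $\T_n$ into $\lceil n/R\rceil^d$ cubic cells of side $R$, some of them truncated. Fix the starting point, the number of units, the indices of the irregular units and their steps. Suppose that there are $j$ regular units. Given the cell in which a regular block starts, the next regular block starts in a known cube of side $5R$. So there are at most $7^{dj}$ possible sequences of cells.

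Fix such a sequence, in which the cell $\Delta$ occurs $j_\Delta$ times. Bound each regular connector by (\ref{eq:q}). The regular blocks are now freely placed in their cells, and the regular units contribute at most
$$\big(Ce^Kr^{-d}z^\ell n_0\big)^j\prod_\Delta Q_{j_\Delta}\leq\big(C_1K^{2d}e^K\big)^j\prod_\Delta Q_{j_\Delta},$$
where $C_1=C_1(d)$. Define $K'$ by $e^{K'}=4\cdot7^dC_1K^{2d}e^K$. By lemma \ref{le:cell}, the sum over the sequences of cells is at most
$$4^{-j}\exp\Big(\lceil n/R\rceil^d\,\frac{(K+C\ln K)^2}{2p}\Big).$$
Each unit, regular or not, now carries a factor $1/4$. The remaining sum is at most $\sum_{i\geq0}2^{-i}=2$. Therefore
$$\varlimsup_{n\to\infty}\frac{\ln Z^\T_n(h)}{n^d}\leq\frac{(K+C\ln K)^2}{2pR^d}=\Big(1+\frac{C\ln K}K\Big)^2\frac{(1+3K^{-1/2})^d}{2vr^4}.$$
As $r^{-4}\leq h^2$, the upper bound follows by letting $h\downarrow0$ and then $K\to\infty$. \qed

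\subsection{Proof of theorem \ref{th:main}: the lower bound}
We first build a sparse path out of bridges. We then replace some of its bridges by long excursions, which form a hard-core gas.

Fix $\delta\in(0,1/100)$, then a large integer $k\geq1/\delta$, then a large $K$. We write $C_k$ for constants which depend on $d,\delta,k$ but not on $K$ or $h$, and $C_K$ for constants which may also depend on $K$. The symbol $o(\cdot)$ refers to $h\downarrow0$. In this subsection,
\begin{equation}\label{eq:par}
R=kr,\qquad p=v\ell^2R^{-d},\qquad m=\lfloor K/p\rfloor\leq\frac{C_k}K\,r^{d-4}.
\end{equation}
Note that $m\to\infty$. Put $\theta=P_\ell(\rad\leq\delta R)$ and $\lambda=e^{(1-\delta)K}$. By (F3), $\theta\geq e^{-\delta K}$ if $k$ and $K$ are large and $h$ is small. Hence $\lambda\leq\theta e^{h\ell}$.

A \emph{bridge} from $a$ to $b$ is a random walk $\beta$ from $a$ to $b$, self-avoiding as always, with law $z^{|\beta|}/G(b-a)$. By (F2), there is $C_0=C_0(d)$ such that
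\begin{equation}\label{eq:3G}
P(u\in\beta)\leq\frac{G(u-a)G(b-u)}{G(b-a)}\leq C_0\big(G(u-a)+G(u-b)\big).
\end{equation}
All our bridges have a random displacement of size at most $4r$, which takes each value with probability at most $r^{-d}$. By (F2) again,
\begin{equation}\label{eq:ac}
P(\beta-\beta_0=\omega)\leq Cr^{-2}z^{|\omega|}.
\end{equation}
Call a bridge \emph{tame} if $|\beta|\leq kr^2$ and $\rad(\beta)\leq\delta R$. By (\ref{eq:ac}), (\ref{eq:tail}) and (F3), for $k$ large and $h$ small,
\begin{equation}\label{eq:tame}
P(\beta\text{ is not tame})\leq Ck^{-3/2}+Cke^{-c\delta^2k}\leq\frac{\delta^2}{10k}.
\end{equation}

We now define a probability measure $\bF$. All the random choices below are independent.
\begin{itemize}
\item A \emph{link} from $a$ to $b$, where $|a-b|\leq2R$, is a sequence of $k$ bridges joining $a,y_1,\dots,y_{k-1},b$. Here $y_i=\lfloor a+i(b-a)/k\rfloor+U_i$, with $U_i$ uniform in $\Lambda_r$.
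\item Let $a_0,\dots,a_{8m+1}$ be uniform in $\Lambda_r$. The \emph{scaffold} is the sequence of bridges $\beta_j$ from $a_{j-1}$ to $a_j$, for $1\leq j\leq8m+1$. The $4m$ even indices $j$ are called \emph{slots}.
\item For each slot $j$, take a \emph{core}: a walk with law $P_\ell(\cdot\mid\rad\leq\delta R)$, translated to start at a uniform point of $\Lambda_R$. The \emph{excursion} $x_j$ consists of a link from $a_{j-1}$ to the start of the core, the core, and a link from its end to $a_j$.
\end{itemize}
Bridges and cores are called \emph{pieces}. An excursion is tame if its $2k$ bridges are. Let $\pi_j$ be the conditional law of $x_j$ given the scaffold, restricted (without normalization) to tame excursions.

For a set $I$ of slots, the \emph{chain} $\cC_I$ is the scaffold with $\beta_j$ replaced by $x_j$ for all $j\in I$. It is \emph{admissible} if its bridges are tame and any two non-consecutive pieces are disjoint. Tame excursions and admissible chains lie in a fixed cube $\Lambda^*$ of side $n^*\leq(1+7\delta)R$.

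\begin{lemma}\label{le:chain}
For small $h$ and every $I$,
$$\lambda^{\#I}\,\bF(\cC_I\text{ is admissible})\leq C_k^m\,Z_{n^*}(h).$$
\end{lemma}

\proof
Let $b\leq C_km$ be the number of bridges in $\cC_I$. The terminal point of each bridge is fixed by its own uniform variable, which has at least $r^d$ values. Hence a given chain of total length $t$ has probability at most $(Cr^{-2})^b\theta^{-\#I}z^t$. The left-hand side is therefore at most
\begin{equation}\label{eq:chains}
(Cr^{-2})^b\sum_{\text{admissible chains}}z^te^{h\ell\#I}.
\end{equation}

Given an admissible chain, follow the first piece until it first meets the second. From that point follow the second piece until it first meets the third, and so on. This produces a walk $\omega\subset\Lambda^*$. At each junction we have erased a loop made of two walks: the end of one piece and the beginning of the next. At most one of the two belongs to a core.

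The chain is determined by $\omega$, by these pairs of walks up to translation, and by the lengths of the bridges. There are at most $(kr^2+1)^b$ choices for the lengths. Each step of a core is either erased or belongs to $\omega$. So, once $\omega$ is given the weight $(ze^h)^{|\omega|}$, each junction contributes to (\ref{eq:chains}) at most
$$\sum_x\sum_{s\geq0}c_s(x)z^se^{h\min(s,\ell)}G(x).$$
Since $h\ell$ is bounded, this tends to $\|G\|_2^2$ as $h\downarrow0$, by dominated convergence. It is thus at most $C$ for small $h$, and the lemma follows. \qed

\medskip
Next we force the scaffold to be admissible, at a bounded cost per bridge.

\begin{lemma}\label{le:scaffold}
There is a probability measure $\bS\leq2^{8m+1}\bF$ with the following properties.
\begin{enumerate}
\item[(i)] The scaffold is almost surely admissible. Given the scaffold, the excursions have the same law as under $\bF$.
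\item[(ii)] Let $J$ be a set of indices. Let $\psi\geq0$ depend only on the $a_j$ with $j\in J$, and on the $\beta_j$ and $x_j$ with $\{j-1,j\}\subset J$. Then $\bS(\psi)\leq2^{\#J}\bF(\psi)$.
\end{enumerate}
\end{lemma}

\proof
Let $\Phi_j(a)$ be the sum of $G(u-a)$ over $u\in\beta_1\cup\dots\cup\beta_j$, with $\Phi_j=0$ for $j\leq0$. We draw $a_0$, and then the pairs $(a_j,\beta_j)$ one at a time. Each pair has its $\bF$-law given the past, conditioned on the event
$$\big\{\beta_j\text{ is tame},\quad\Phi_{j-1}(a_j)\leq1/(8C_0),\quad\beta_j\text{ avoids }\beta_1,\dots,\beta_{j-2}\big\}.$$

This event has probability at least $1/2$. Indeed, the first condition is handled by (\ref{eq:tame}). The mean of $\Phi_{j-1}$ over $\Lambda_r$ is at most $C_kmr^2r^{2-d}\leq C_k/K$, which handles the second by Markov's inequality. If the second holds, then $\Phi_{j-2}\leq1/(8C_0)$ at both $a_{j-1}$ and $a_j$. The third then fails with probability at most $1/4$, by (\ref{eq:3G}).

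We finally add the excursions as under $\bF$. This gives (i) and the bound on $\bS$. For (ii), integrate out the excursions and then the pairs $(a_j,\beta_j)$, in decreasing order of $j$. When $j\in J$, bound the conditional law by twice the $\bF$-law, under which $a_j$ is uniform whatever the past. When $j\notin J$, the remaining integrand does not depend on $(a_j,\beta_j)$. \qed

\medskip
Fix the scaffold. Give to a tame excursion $y$ of slot $j$ the weight $\pi(y)=\pi_j(y)$. Two excursions are \emph{incompatible} if they meet or belong to the same slot. For an excursion $x$ of slot $j$, put
$$\tau(x)=\sum\pi(y)\pi(y').$$
The sum runs over the incompatible pairs $y,y'$ of tame excursions of slots other than $j$ which both meet $x$. We say that $x$ is \emph{good} if:
\begin{enumerate}
\item[(a)] the scaffold with $\beta_j$ replaced by $x$ is admissible;
\item[(b)] the mean of $V(\gamma,\gamma')$ is at most $(1+\delta)v\ell^2$, where $\gamma$ is the core of $x$ and $\gamma'$ is an independent core;
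\item[(c)] $\sum_{i\neq j}\pi_i(\text{some bridge of the excursion meets }x)\leq\delta pm$;
\item[(d)] $\tau(x)\leq\lambda^{-2}$.
\end{enumerate}

\begin{lemma}\label{le:good}
For $K$ large and $h$ small, $\bS(x_j\text{ is not good})\leq\delta^2$ for every slot $j$.
\end{lemma}

\proof
By (\ref{eq:tame}), $x_j$ fails to be tame with probability at most $\delta^2/5$. The scaffold lies in $[-2\delta R,2\delta R]^d$, so the core meets it with probability at most $(3\delta)^d\leq\delta^2/5$. By (\ref{eq:v}) and $\theta\geq e^{-\delta K}$, condition (b) fails with probability $o(1)$.

Each of the remaining estimates is a sum of terms which involve at most six of the $a_i$. By lemma \ref{le:scaffold}(ii), we may compute these terms under $\bF$, on the event that the bridges involved are tame. Under $\bF$, excursions of different slots are independent.

\emph{Contacts with bridges.} The two endpoints of a bridge of an excursion take a given pair of values with probability at most $r^{-2d}$. So this bridge equals a given $t$-step walk with probability at most $Cr^{-d-2}z^t$. Since $(t+1)c_t$ such walks pass through a given site $u$,
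\begin{equation}\label{eq:one}
\bF(u\text{ belongs to a tame bridge of }x_j)\leq C_kr^{2-d}.
\end{equation}
Hence a bridge of $x_j$ meets some $\beta_i$ with $|i-j|\geq2$ with probability at most $C_kmr^{4-d}\leq C_k/K$. A tame excursion has at most $2\ell$ sites when $K$ is large. By (\ref{eq:one}), the sum in (c) has mean at most $C_km\ell r^{2-d}\leq C_kpm/K$. So (c) fails with probability at most $C_k/K$.

\emph{Comparison with independent walks.} As in the proof of lemma \ref{le:chain}, the law of $(\beta_{j-1},x_j,\beta_{j+1})$ on the tame event is at most $C_K$ times the law of a \emph{free string}. By this we mean a concatenation of independent uniform walks, started at an independent uniform point of $\Lambda_r$. The length is $\ell$ for the core, and uniform in $\{0,\dots,kr^2\}$ for each bridge. By (F3) and (F4), two non-consecutive pieces of a free string meet with probability $o(1)$. This completes the treatment of (a).

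\emph{Condition (d).} The same comparison holds for $x_j$ alone. Let $\Gamma(u)$ be the mean number of ordered pairs of times at which the positions of the corresponding free string differ by $u$. Then $\|\Gamma\|_1\leq C_Kr^4$. Fix the earlier time and the piece containing the later one, and use (F1). This shows that $\Gamma\leq C_Kr^2\,G*\sigma$ for some probability measure $\sigma$. In particular $\Gamma\leq C_Kr^2$. Since $G*G$ is bounded and vanishes at infinity,
\begin{equation}\label{eq:gamma}
\|\Gamma*G*G\|_\infty=o(r^4).
\end{equation}

A tame excursion contains two given sites $u,u'$ with probability at most $C_Kr^{-d}\Gamma(u'-u)$. Summing over three meeting points in $\Lambda^*$, we see that tame excursions of three different slots meet pairwise with probability at most
$$C_Kr^{-2d}(\Gamma*\Gamma*\Gamma)(0)\leq C_Kr^{4-2d}\|\Gamma*G*G\|_\infty=o(r^{8-2d}).$$
By (\ref{eq:par}), the pairs $y,y'$ from different slots contribute $o(1)$ to the mean of $\tau(x_j)$.

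It remains to consider the pairs from a single slot $i$. For $u\in\Lambda^*$ we have
$$\pi_i(\text{the excursion contains }u)\leq C_K\big(G(u-a_{i-1})+G(u-a_i)\big).$$
This follows from (\ref{eq:3G}), because the random endpoints and the core contribute at most $C_Kr^{2-d}\leq C_KG(u-a_i)$. Sum over $u\in x_j$, square, and average over $a_{i-1}$, $a_i$ and $x_j$. We get
$$\bF\big(\pi_i(\text{the excursion meets }x_j)^2\,;\,x_j\text{ tame}\big)\leq C_Kr^{-d}(\Gamma*G*G)(0)=o(r^{4-d}).$$
The sum over $i$ is $o(1)$. As $\lambda$ does not depend on $h$, condition (d) fails with probability $o(1)$.

Altogether, $x_j$ is not good with probability at most $2\delta^2/5+C_k/K+o(1)$. \qed

\medskip
Call a slot $j$ \emph{usable} if its good excursions have $\pi_j$-mass at least $1-\delta$. For a set $I$ of slots, put
$$\Xi_I=\sum_Y\prod_{y\in Y}\lambda\pi(y),$$
where $Y$ runs over the sets of pairwise compatible good excursions with slots in $I$. The next lemma adapts the occupancy argument of \cite{DJPR} and \cite{JJP}.

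\begin{lemma}\label{le:gas}
If at least $2m$ slots are usable and $K$ is large, then $\ln\Xi_I\geq(\frac12-4\delta)Km$ for some $I$.
\end{lemma}

\proof
We build $I$ one slot at a time, starting from $\Xi_\emptyset=1$. Suppose that $\#I<m$. Let $Y$ be random, with probabilities proportional to the terms of $\Xi_I$. Let $x$ be a good excursion of a slot outside $I$. Let $\mathcal N_x$ be the set of good excursions with slots in $I$ which meet $x$. We claim that
\begin{equation}\label{eq:occ}
P(Y\cap\mathcal N_x=\emptyset)\geq\exp\big(-E\,\#(Y\cap\mathcal N_x)-1\big).
\end{equation}

Condition on $Y\setminus\mathcal N_x$. Let $H$ be the set of elements of $\mathcal N_x$ which are compatible with it, and let $s=\lambda\sum_{y\in H}\pi(y)$. Then $Y\cap\mathcal N_x$ is a hard-core gas on $H$, whose partition function is at most $e^s$. So it is empty with probability at least $e^{-s}$.

An element $y\in H$ is present with probability $\lambda\pi(y)$ times the probability that no element incompatible with $y$, including $y$, is present. This is at most $\lambda\pi(y)$. By a union bound, it is then at least $\lambda\pi(y)(1-\sum_{y'}\lambda\pi(y'))$, where $y'$ runs over the elements of $H$ incompatible with $y$. The conditional mean of $\#(Y\cap\mathcal N_x)$ is thus at least $s-\lambda^2\tau(x)\geq s-1$. Jensen's inequality gives (\ref{eq:occ}).

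For a usable slot $i\notin I$, we deduce from (\ref{eq:occ}) and Jensen's inequality that
$$\frac{\Xi_{I\cup\{i\}}}{\Xi_I}\geq\lambda\sum_{x\text{ good}}\pi_i(x)P(Y\cap\mathcal N_x=\emptyset)\geq\lambda(1-\delta)\exp\Big(-1-\frac{S_i}{1-\delta}\Big),$$
where $S_i=E\sum_{y\in Y}\pi_i(\text{the excursion meets }y)$.

Let $y$ be good. The core of $x_i$ starts at a uniform point of $\Lambda_R$. By (b), it meets the core of $y$ with probability at most $(1+\delta)p$. It meets a bridge of $y$ with probability at most $C_k\ell r^2R^{-d}\leq\delta p$. At least $m$ usable slots lie outside $I$. By (c), on average over these slots, the bridges of $x_i$ contribute at most $\delta p$ to $\pi_i(\text{the excursion meets }y)$.

Hence some usable $i\notin I$ has $S_i\leq(1+3\delta)p\,\#I$, and we add it to $I$. After $m$ steps,
$$\ln\Xi_I\geq m\big((1-\delta)K-2\big)-(1+5\delta)\frac{pm^2}2\geq\Big(\frac12-4\delta\Big)Km,$$
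because $pm\leq K$. \qed

\medskip
\noindent\emph{Proof of the lower bound.}
By lemma \ref{le:good} and Markov's inequality, each slot is usable with $\bS$-probability at least $1-\delta$. So at least $2m$ slots are usable with $\bS$-probability at least $1/2$.

By (a), inserting any compatible set of good excursions into the scaffold gives an admissible chain. Lemmas \ref{le:scaffold} and \ref{le:gas} therefore yield
$$\sum_I\lambda^{\#I}\,\bF(\cC_I\text{ is admissible})\geq2^{-8m-2}e^{(\frac12-4\delta)Km}.$$
There are $2^{4m}$ sets $I$. By lemma \ref{le:chain}, for $K$ large,
$$\ln Z_{n^*}(h)\geq\Big(\frac12-4\delta\Big)Km-C_km\geq\Big(\frac12-5\delta\Big)Km .$$

Now $Km\sim R^d/(vr^4)\sim h^2R^d/v$. Since $d\geq5$, we have $R^dr^{-4}\geq k^4R$. So the term $Cn^*$ in (\ref{eq:super}) is at most $\delta Km$ if $k$ was chosen large enough. We obtain
$$\varliminf_{h\downarrow0}\frac{f(h)}{h^2}\geq\frac{\frac12-6\delta}{(1+7\delta)^dv}.$$
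Letting $\delta\downarrow0$ and using (\ref{eq:order}) completes the proof of theorem \ref{th:main}. \qed

\subsection{Proof of corollaries \ref{co:density} and \ref{co:flory}}
Let $Z(h)$ be any of the three partition functions. By Markov's inequality,
$$\mathbb{P}_{n,h}\Big(\pm\Big(\frac{|\omega|}{n^d}-\frac hv\Big)>\epsilon\frac hv\Big)\leq\frac{Z((1\pm\epsilon)h)}{Z(h)}\,e^{\mp\epsilon(1\pm\epsilon)h^2n^d/v}.$$
By theorem \ref{th:main}, the upper limit of $n^{-d}$ times the logarithm of the right-hand side is $-(\epsilon^2/2+o(1))h^2/v$ as $h\downarrow0$. At the critical point we use
$$\mathbb{P}_{n,0}(|\omega|>\rho n^d)\leq e^{-h\rho n^d}Z(h)/Z(0),$$
with $h>0$ small. Here $\varliminf_nn^{-d}\ln Z(0)\geq0$ by proposition \ref{pr:f}. This proves corollary \ref{co:density}.

The upper bound in corollary \ref{co:flory} follows from $c_{t,n}z^t\leq e^{-ht}Z(h)$ with $h=v\rho$. For the lower bound, take $\epsilon'$ small and $h=v\rho/(1-\epsilon')$. By corollary \ref{co:density}, for large $n$, at least half of $Z(h)$ comes from lengths $t'$ with $t\leq t'\leq(1+\epsilon')hn^d/v$. For these lengths $c_{t',n}\leq c_{t,n}c_{t'-t}$, so $c_{t',n}z^{t'}\leq Cc_{t,n}z^t$. Hence
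$$c_{t,n}z^t\geq cn^{-d}Z(h)\,e^{-(1+\epsilon')h^2n^d/v}.$$
Theorem \ref{th:main} gives the result when $\epsilon'$, and then $\rho$, are small enough. \qed

\end{document}
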